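\documentclass[10pt,oneside]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{subsection}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{theoremx}{Theorem}
\renewcommand{\thetheoremx}{\Alph{theoremx}}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand{\opn}[1]{\operatorname{#1}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Cp}{\mathbb{C}_p}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bB}{\mathbb{B}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Lp}{\mathscr{L}_p}
\newcommand{\m}{\mathfrak{m}}
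\newcommand{\p}{\mathfrak{p}}
\newcommand{\ff}{\mathbf{f}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\FL}{\mathrm{FL}}
\newcommand{\hatot}{\mathbin{\hat{\otimes}}}
\newcommand{\smat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\title{Triple product $p$-adic $L$-functions in arbitrary slope}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a square-root triple product $p$-adic $L$-function with no ordinarity or finite slope condition on any of the three forms. It is an element of a finitely generated module over the product of three big Hecke algebras. This one element interpolates the trilinear periods in the balanced region and in all three unbalanced regions, at every level at $p$, including for forms which are supercuspidal at $p$. The proof rests on a finiteness theorem for tensor products of mod $p$ representations of $\opn{PGL}_2(\Q_p)$, on $p$-adic uniformisation, and on a reciprocity law for the cup product on completed cohomology.
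\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The central value of the $L$-function of a triple of modular forms is essentially the square of a trilinear period \cite{HK,Ich}. The nature of this period depends on the weights. When they are \emph{balanced}, it is a finite sum on a definite quaternion algebra. When one weight is at least the sum of the other two, it is a Petersson product on a Shimura curve. There are thus four regions of weights, and each has its own $p$-adic $L$-function. These were constructed for Hida families in \cite{HT,DR,Hs} and for finite slope families in \cite{GS,AI}. Graham, Pilloni and Rodrigues Jacinto \cite{GPRJ} obtained an unbalanced function in which two forms range over the whole eigencurve, while the dominant form moves in a small Coleman family. In the Rankin--Selberg case, Hao and Loeffler \cite{HL} let the non-dominant form vary in a universal deformation space, the dominant form being ordinary.

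Two difficulties appear if one wishes to vary all three forms in universal families.
\begin{itemize}
\item Each of these constructions projects to a finite slope subspace. A form which is supercuspidal at $p$ is lost under this projection, and no scalar-valued $p$-adic $L$-function is predicted when it is dominant.
\item A universal family contains points of all four regions. Their periods are computed on different quaternion algebras and in different cohomology theories.
\end{itemize}

For a single modular form, the first difficulty was overcome by Nakamura \cite{Nak} and Colmez--Wang \cite{CW}. In their work a function is replaced by an element of a finitely generated module over the deformation ring, and $L$-values are extracted by linear forms coming from $p$-adic Hodge theory. The purpose of this article is to construct such an element for triple products, and to show that it accounts for all four regions at once.

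\subsection{The main result}

Let $p\geq5$ and $G=\opn{PGL}_2(\Q_p)$. Fix a finite set $\Sigma$ of primes different from $p$, which will be the set where the local root numbers away from $p$ equal $-1$. Let $B$ and $B'$ be the definite and the indefinite quaternion algebra whose ramification away from $p\infty$ is $\Sigma$. Exactly one of them is split at $p$.
\begin{itemize}
\item If $\#\Sigma$ is odd, then $B$ is split at $p$. We let $\Pi$ be its space of $p$-adic automorphic forms, and put $\Gamma=G$ and $d=0$.
\item If $\#\Sigma$ is even, then $B'$ is split at $p$. We let $\Pi$ be the completed $\rH^1$ of its Shimura curves, and put $\Gamma=G\times\opn{Gal}_{\Q_p}$ and $d=1$. The setting of \cite{AI,GPRJ} is $\Sigma=\varnothing$.
\end{itemize}
Let $\Pi_1,\Pi_2,\Pi_3$ be three non-Eisenstein localisations of $\Pi$, with big Hecke algebras $\TT_i$. Put $\TT=\TT_1\hatot\TT_2\hatot\TT_3$ and
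\[
\bS=\varprojlim_n\opn{Ext}^d_\Gamma\big(\Pi_2/\varpi^n\otimes\Pi_3/\varpi^n,\ \Pi_1/\varpi^n\big).
\]
The product of functions (for $d=0$), or the cup product (for $d=1$), defines an element $\Lp\in\bS$.

\begin{theoremx}\label{ThmA}
The $\TT$-module $\bS$ is finitely generated, and $\Lp$ has the following interpolation property. Let $\ff=(f_1,f_2,f_3)$ be classical eigenforms of any level at $p$ defining a point $x\colon\TT\to\Cp$, taken on $B$ if their weights are balanced and on $B'$ otherwise. If $\#\Sigma$ is even and the weights are unbalanced, suppose that the dominant form is not $\theta$-critical. Then the linear form
\[
\lambda_\ff\colon\bS\otimes_{\TT,x}\Cp\to\Cp
\]
constructed in \S\ref{SecL} sends $\Lp$ to the trilinear period $I(\ff)$.
\end{theoremx}

As $\Sigma$ and the tame level vary, this covers every triple of residually irreducible newforms with trivial characters and global root number $+1$, apart from the $\theta$-critical exception. That exception never occurs for supercuspidal forms, and it is also excluded in \cite{GPRJ}.

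We stress that $\bS$ depends only on the three representations $\Pi_i$, and that $\lambda_\ff$ is assembled from the three forms separately by operations on local period domains. The global product enters only through $\Lp$. When $\#\Sigma$ is even, the link between $\Lp$ and periods is the following reciprocity law. Here $A_i$ denotes the localisation of the space of $p$-adic automorphic forms on $B$, which is now \emph{ramified} at $p$.

\begin{theoremx}\label{ThmB}
Suppose that $\#\Sigma$ is even. The Lubin--Tate tower gives rise to a map
\[
\Phi\colon\bS\to\opn{Hom}_{B_p^\times}(A_2\hatot A_3,A_1),
\]
linear for all three Hecke actions, which sends $\Lp$ to the product of functions.
\end{theoremx}

\begin{remark}
Theorem \ref{MainThm} contains two complements. When $\#\Sigma$ is odd, the element $\Lp$ is determined by its balanced specialisations, so these determine the unbalanced periods. Moreover, finitely many tame translates of $\Lp$ detect the non-vanishing of all the central values. This bears on the question of global test vectors raised in \cite[\S7.2.2]{GPRJ}.
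\end{remark}

\begin{remark}
We treat only trivial central characters. We do not compute the rank of $\bS$, and we do not show that the forms $\lambda_\ff$ vary analytically in finite slope families. In particular, we do not reprove the existence of the scalar functions of \cite{AI,GPRJ}.
\end{remark}

We now outline the proof. By Nakayama's lemma and local--global compatibility, finite generation reduces to the finiteness of $\opn{Ext}^j_G(V_2\otimes V_3,V_1)$ for mod $p$ representations $V_i$ of finite length. (Invariant trilinear forms themselves vanish for infinite-dimensional irreducible $V_i$ \cite{Fan}; see \cite{ChW} for derived branching to a torus.) Each $V_i$ is the homology of a coefficient system on the Bruhat--Tits tree. Three points of a tree have a median, and they leave it in different directions. Sorting triples of cells by their median, we resolve $V_1\otimes V_2\otimes V_3$ by compact inductions of \emph{admissible} representations.

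For the interpolation property, we use that a modular form on $B'$, restricted to the basic locus, is a $p$-adic automorphic form on $B$ with values in differential forms on a Rapoport--Zink space. Hence any equivariant product on $p$-adic automorphic forms induces Rankin--Cohen brackets on the basic locus. When $\#\Sigma$ is odd, this locus is the whole curve. When $\#\Sigma$ is even, we must also extend the Petersson functional to forms on the supersingular locus.

Finally, for Theorem \ref{ThmB}, we regard a function on a supersingular fibre of the Hodge--Tate period map as a divisor, and take its class. The self-intersection formula recovers the product of two functions from the cup product of their classes, multiplied by $c_1(N)^2$, where $N$ is the normal bundle. Although $N$ lives on a curve, $c_1(N)^2$ is non-zero, because of the Tate twist in the Hodge--Tate filtration.

\subsection{Structure of the article}

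In \S\ref{SecMain} we introduce the objects and state the main theorem precisely. The local finiteness theorem is proved in \S\ref{SecLocal}, and finite generation is deduced in \S\ref{SecFG}. In \S\ref{SecRec} we define $\Lp$ for even $\#\Sigma$ and prove Theorem \ref{ThmB}. The interpolation property is established in \S\ref{SecL}.

\subsection{Notation and conventions}

\begin{itemize}
\item $\OO$ is the ring of integers of a sufficiently large finite extension of $\Q_p$, with uniformiser $\varpi$ and residue field $\F$. We put $\Lambda_n=\OO/\varpi^n$, and fix an isomorphism $\Cp\cong\mathbb{C}$.
\item $K_0=\opn{PGL}_2(\Z_p)$, and $K_c$ is its principal congruence subgroup of level $p^c$. We let $Q\subset G$ be the upper triangular Borel subgroup, $n(a)=\smat1a01$, $N_0=n(\Z_p)$ and $\delta=\opn{diag}(p,1)$.
\item Ext groups are taken in categories of smooth representations. Homomorphisms between $p$-adically complete modules are continuous.
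\item For even $k\geq2$, $W_k$ is the irreducible algebraic representation of $\opn{PGL}_2$ over $\Cp$ of dimension $k-1$. On a Shimura curve, $\omega^k=\Omega^1(\log\text{cusps})^{\otimes k/2}$.
\end{itemize}

\section{\texorpdfstring{$p$}{p}-adic automorphic forms and the main result}\label{SecMain}

\subsection{Completed cohomology}

Let $\mathbf{J}$ and $\mathbf{J}'$ be the adjoint groups of $B^\times$ and $B'^\times$, and let $J$ and $J'$ be their $\Q_p$-points. We identify $\mathbf{J}(\mathbb{A}_f^p)=\mathbf{J}'(\mathbb{A}_f^p)$ and fix a neat compact open subgroup $K^p$. Put
\[
S=\mathbf{J}(\Q)\backslash\mathbf{J}(\mathbb{A}_f)/K^p,\qquad A=C(S,\OO).
\]
Every compact open subgroup of $J$ acts freely on $S$, with finitely many orbits. For a compact open $U\subset J'$, let $X_U$ be the compactified Shimura curve of $\mathbf{J}'$ of level $UK^p$. We set $\Pi=A$ if $\#\Sigma$ is odd, and
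\[
\Pi=\varprojlim_n\varinjlim_U\rH^1(X_{U,\overline{\Q}},\Lambda_n)
\]
if $\#\Sigma$ is even. In both cases $\Pi$ is $\OO$-flat and $\Pi/\varpi$ is an admissible representation of $G$.

Let $\bT$ be the polynomial $\OO$-algebra on the Hecke operators $T_\ell$ at the good primes $\ell\neq p$. These always act by pullback and trace along the usual correspondences. Fix maximal ideals $\m_1,\m_2,\m_3\subset\bT$ in the support of $\Pi$, with residue field $\F$ and with absolutely irreducible residual Galois representations. Let $\Pi_i\subset\Pi$ and $A_i\subset A$ be the corresponding direct summands. The big Hecke algebra $\TT_i$ of $\Pi_i$ is a complete Noetherian local ring, topologically generated by finitely many $T_\ell$.

We define $\TT$ and $\bS$ as in the introduction, the $n$-th Ext group being taken over $\Lambda_n$. We also put
\[
\bB=\opn{Hom}_J(A_2\hatot A_3,A_1).
\]
For $g=(g_2,g_3)\in\mathbf{J}(\mathbb{A}_f^p)^2$, define $\opn{mult}_g\in\bB$ by
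\begin{equation}\label{multg}
\opn{mult}_g(a,a')=\opn{pr}_{A_1}\opn{Tr}(g_2a\cdot g_3a'),
\end{equation}
where the trace is from level $K^p\cap g_2K^pg_2^{-1}\cap g_3K^pg_3^{-1}$ to level $K^p$.

If $\#\Sigma$ is odd, then $\bS=\bB$, and we set $\Lp^g=\opn{mult}_g$ and $\Phi=\opn{id}$. If $\#\Sigma$ is even, $\Lp^g$ and $\Phi$ are defined in \S\ref{SecRec}. In both cases $\Lp$ is the element attached to $g=(1,1)$.

\subsection{Relation to classical forms}

We write $[\,\cdot\,,\cdot\,]_\nu$ for the $\nu$-th Rankin--Cohen bracket, recalled in \eqref{RC}.

\begin{definition}
A \emph{test datum} is a triple $\ff=(f_1,f_2,f_3)$ of non-zero $\bT$-eigenforms over $\Cp$ of even weights $k_i\geq2$, such that the eigenvalues of $f_i$ lift $\m_i$, and which is of one of the following kinds.
\begin{enumerate}
\item (Balanced.) Each weight is less than the sum of the other two, and $f_i\in C(S,W_{k_i})^U$ for a compact open $U\subset J$. Fixing a non-zero invariant trilinear form on $W_{k_1}\otimes W_{k_2}\otimes W_{k_3}$, we put
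\[
I(\ff)=\sum_{s\in S/U}\langle f_1(s),f_2(s),f_3(s)\rangle.
\]
\item (Unbalanced.) Up to a permutation of the indices, $k_1=k_2+k_3+2\nu$ with $\nu\geq0$, and $f_i\in\rH^0(X_{U,\Cp},\omega^{k_i})$ for a compact open $U\subset J'$. We call $f_1$ the dominant form, and put
\[
I(\ff)=\ell_{f_1}([f_2,f_3]_\nu),\qquad\ell_{f_1}=\langle f_1,-\rangle_{\mathrm{Pet}}/\langle f_1,f_1\rangle_{\mathrm{Pet}}.
\]
\end{enumerate}
\end{definition}

The eigenvalues of a test datum define a point $x\colon\TT\to\Cp$. For odd $\#\Sigma$ this is clear in the balanced case and follows from \eqref{Unif} in the unbalanced case. For even $\#\Sigma$ it follows from the Eichler--Shimura and Jacquet--Langlands correspondences. Let $L(x,s)$ be the triple product $L$-function of the three associated representations of $\opn{PGL}_2$, and let $\Sigma(x)$ be the set of primes $\ell\neq p$ at which its local root number is $-1$.

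We use the following results of Prasad, Harris--Kudla and Ichino \cite{Pra,HK,Ich}. The square of the absolute value of $I(\ff)$ is $L(x,\frac12)$ times a product of local integrals and non-zero normalising factors. The period is non-zero on some triple of vectors in the three automorphic representations if and only if $\Sigma(x)=\Sigma$ and $L(x,\frac12)\neq0$.

Suppose now that $\#\Sigma$ is even. The Hodge--Tate period map divides the ordinary locus of $X_{U,\Cp}$ into disjoint affinoids indexed by the $U$-orbits on $\PP^1(\Q_p)$. Let $\infty$ be the point fixed by $Q$, and let $\Theta\colon\omega^{2-k}\to\omega^k$ be the Bol operator, usually written $\theta^{k-1}$.

\begin{definition}\label{DefCrit}
An eigenform of weight $k$ is \emph{$\theta$-critical} if its $\bT$-eigenspace in $\varinjlim_U\rH^0(X_{U,\Cp},\omega^k)$ contains a non-zero $N_0$-invariant vector $f$ such that:
\begin{itemize}
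\item $f$ is an eigenvector of $U_p=\sum_{a=0}^{p-1}n(a)\delta$ with non-zero eigenvalue;
\item $f$ lies in the image of $\Theta$ on a strict neighbourhood of the affinoid above $\infty$, at some level $U$.
\end{itemize}
\end{definition}

A form which is supercuspidal at $p$ has no vector satisfying the first condition. On modular curves, the definition says that a twist is $\theta$-critical in the usual sense. This forces the local Galois representation to be a sum of two characters \cite[\S2.2]{Bel}.

\subsection{The main theorem}

We call a test datum \emph{good} unless $\#\Sigma$ is even, the datum is unbalanced, and its dominant form is $\theta$-critical.

\begin{theorem}\label{MainThm}\leavevmode
\begin{enumerate}
\item The module $\bS$ is finitely generated over $\TT$.
\item For every good test datum $\ff$ with point $x$, the map $\lambda_\ff$ of Definition \ref{DefLambda} factors through $\bS\otimes_{\TT,x}\Cp$, and $\lambda_\ff(\Lp)=I(\ff)$.
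\item If $\#\Sigma$ is odd, then $\Lp$ is the only element of $\bS$ satisfying (2) for all balanced data.
\item There is a finite set $\mathcal{G}\subset\mathbf{J}(\mathbb{A}_f^p)^2$ with the following property. Let $x$ be the point of a good test datum, with $\Sigma(x)=\Sigma$. Then $L(x,\frac12)\neq0$ if and only if $\lambda_\ff(\Lp^g)\neq0$ for some $g\in\mathcal{G}$ and some test datum $\ff$ with point $x$.
\end{enumerate}
\end{theorem}

\section{Tensor products of mod \texorpdfstring{$p$}{p} representations}\label{SecLocal}

In this section all representations are smooth and have coefficients in $\F$.

\subsection{The setting}

\begin{theorem}\label{LocalThm}
Let $V_1,V_2,V_3$ be representations of $G$ of finite length. For every $j$, the spaces
\[
\opn{Ext}^j_G(V_1\otimes V_2\otimes V_3,\F)\qquad\text{and}\qquad\opn{Ext}^j_G(V_2\otimes V_3,V_1)
\]
are finite-dimensional.
\end{theorem}

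Let $\mathcal{T}$ be the Bruhat--Tits tree and $v_0$ the vertex fixed by $K_0$. A \emph{cell} is a vertex or an open edge. The \emph{halves} of an edge $e$ are the two components of $\mathcal{T}\smallsetminus e$.

We use two results of Colmez \cite[\S III.3, \S IV.2]{Col}; see also \cite{Em}. Every $V$ of finite length has a finite-dimensional $K_0$-stable subspace $\mathcal{W}$ with the following properties.
\begin{itemize}
\item Put $\mathcal{W}_{gv_0}=g\mathcal{W}$, and $\mathcal{W}_e=\mathcal{W}_v\cap\mathcal{W}_{v'}$ for an edge $e$ with ends $v,v'$. Then the chain complex
\[
\mathcal{C}(V)=\Big[\bigoplus_e\mathcal{W}_e\to\bigoplus_v\mathcal{W}_v\Big]
\]
is a resolution of $V$.
\item The subspace $V^+=\sum_{a\in\Z_p,\,m\geq0}n(a)\delta^m\mathcal{W}$ is an admissible representation of $N_0$.
\end{itemize}

If $Y$ is a half of an edge $e$, then the subcomplex of $\mathcal{C}(V)$ supported on $Y$ is a resolution of $V(Y)=\sum_{v\in Y}\mathcal{W}_v$. This follows from the Mayer--Vietoris sequence of the two halves, since $\mathcal{W}_e\to V$ is injective. For a vertex $y\neq v_0$, let $Y_y$ be the half-tree of points whose geodesic to $v_0$ passes through $y$. The \emph{direction} of $y$ is the first edge of the geodesic from $v_0$ to $y$, viewed as a point of $\PP^1(\F_p)$.

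\subsection{A preliminary lemma}

\begin{lemma}\label{Adm}
Let $c$ be sufficiently large, and let $y_1,\dots,y_r$, with $r\leq3$, be vertices at distance $c$ from $v_0$ with pairwise distinct directions. Then $V_1(Y_{y_1})\otimes\cdots\otimes V_r(Y_{y_r})$ is an admissible representation of $K_c$.
\end{lemma}

\begin{proof}
Let $\mathfrak{a}$ be the augmentation ideal of $\F[\![K_c]\!]$. As $K_c$ is uniform, the graded ring for the $\mathfrak{a}$-adic filtration is the commutative ring $\opn{Sym}\mathfrak{g}$, where $\mathfrak{g}=(K_c/K_{c+1})\otimes\F=\mathfrak{pgl}_2(\F)$.

Let $V$ be one of the $V_i$, let $y$ be at distance $c$ from $v_0$, and put $M_y=V(Y_y)^\vee$. We claim that $M_y$ is finitely generated over $\F[\![K_c]\!]$, and that $\opn{gr}M_y$ is killed by the Borel subalgebra $\mathfrak{b}_y\subset\mathfrak{g}$ fixing the direction of $y$. After conjugating by $K_0$ we may assume that $y=\delta^cv_0$. Then $V(Y_y)=\delta^cV^+$ and $\mathfrak{b}_y$ is lower triangular.

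Put $X=n(1)-1$ and $M=(V^+)^\vee$, a finitely generated $\F[\![X]\!]$-module. For large $c$, the group $K_c$ fixes the finite-dimensional space $V^+[X^2]$, so that
\[
(g-1)M\subset X^2M\qquad\text{for all }g\in K_c.
\]
We have $\delta^cn(1)\delta^{-c}=n(p^c)\in K_c$, so $M_y$ is finitely generated. If $g\in K_c$ is lower triangular, then $\delta^{-c}g\delta^c\in K_c$, and hence $(g-1)M_y\subset\mathfrak{a}^2M_y$. Thus $\mathfrak{b}_y$ kills $\opn{gr}^0M_y$. Since $\opn{gr}M_y$ is generated in degree zero over a commutative ring, the claim follows.

Now let $N=M_{y_1}\hatot\cdots\hatot M_{y_r}$, with the tensor product filtration. By the claim, $\opn{gr}N$ is finitely generated over $\opn{Sym}(\bigoplus_i\mathfrak{g}/\mathfrak{b}_{y_i})$. The diagonal action of $K_c$ induces on it the action of $\mathfrak{g}$ through the map
\[
\mathfrak{g}\to\bigoplus_{i=1}^r\mathfrak{g}/\mathfrak{b}_{y_i}.
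\]
This map evaluates a vector field on $\PP^1$ at $r\leq3$ distinct points, so it is surjective. Therefore $\opn{gr}N/\mathfrak{g}\opn{gr}N$ is finite-dimensional. It surjects onto the graded module of the separated quotient $N/\mathfrak{a}N$, which is consequently finite-dimensional. This is the required admissibility.
\end{proof}

\subsection{The median}

Let $\sigma=(\sigma_1,\sigma_2,\sigma_3)$ be a triple of cells. We say that $\sigma$ \emph{decides} an edge $e$ if two of the $\sigma_i$ lie in the same half of $e$. In that case we orient $e$ towards this half.

At most one edge is undecided. Indeed, suppose that $e\neq e'$ are both undecided. The half of $e$ containing $e'$ and the half of $e'$ containing $e$ cover $\mathcal{T}$, yet each contains at most one of the three $\sigma_i$.

If every edge is decided, then the orientation has a unique sink. A sink exists because all edges outside a finite subtree point towards that subtree. It is unique because two disjoint half-trees cannot each contain two of the $\sigma_i$.

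We define the \emph{median} $m(\sigma)$ to be the undecided edge if there is one, and the sink otherwise. If $\tau$ is a face of $\sigma$, then every edge decided by $\sigma$ is decided by $\tau$ with the same orientation. Hence either $m(\tau)=m(\sigma)$, or $m(\sigma)$ is an edge and $m(\tau)$ is a vertex.

\begin{proof}[Proof of Theorem \ref{LocalThm}]
The complex $\mathcal{C}=\mathcal{C}(V_1)\otimes\mathcal{C}(V_2)\otimes\mathcal{C}(V_3)$ resolves $V_1\otimes V_2\otimes V_3$, and its terms are direct sums indexed by triples of cells. The triples whose median is a vertex span a subcomplex. Fixing an edge $e_0$ at $v_0$, with stabiliser $K_{e_0}$, we obtain an exact sequence of complexes
\begin{equation}\label{Median}
0\to\opn{c-Ind}_{K_0}^G\mathcal{C}_{v_0}\to\mathcal{C}\to\opn{c-Ind}_{K_{e_0}}^G\mathcal{C}_{e_0}\to0,
\end{equation}
where $\mathcal{C}_{v_0}$ and $\mathcal{C}_{e_0}$ are spanned by the triples with median $v_0$ and $e_0$ respectively.

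We claim that these two complexes have admissible homology. Take $c$ as in Lemma \ref{Adm}. Divide $\mathcal{T}$ into the following $K_c$-stable \emph{pieces}: the half-trees $Y_y$ with $y$ at distance $c$ from $v_0$, and each of the finitely many remaining cells. Whether $m(\sigma)$ equals $v_0$, or $e_0$, depends only on the positions of the $\sigma_i$ relative to the edges at $v_0$, and hence only on the pieces containing them. In either case, no two of the $\sigma_i$ lie in half-trees $Y_y$ with the same direction.

Filter $\mathcal{C}_{v_0}$ and $\mathcal{C}_{e_0}$ by the number of $\sigma_i$ which are edges outside the half-trees $Y_y$. The homology of each graded piece is a finite sum of tensor products. Their factors are finite-dimensional spaces, or spaces $V_i(Y_{y_i})$ with distinct directions. These products are admissible by Lemma \ref{Adm}, which proves the claim.

Let $V$ be an admissible representation of $K_0$ or $K_{e_0}$. By Poincar\'e duality, $\opn{Ext}^j_{K_c}(V,\F)$ is dual to the finite-dimensional space $\rH^{3-j}(K_c,V)$. The same holds for any torsion-free open pro-$p$ subgroup, so the Ext groups over $K_0$ or $K_{e_0}$ are finite-dimensional by Hochschild--Serre. The first assertion now follows from \eqref{Median} and Frobenius reciprocity.

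For the second assertion, let $\mathbb{D}=R\underline{\opn{Hom}}(-,\F)$ be derived smooth duality. By \cite[\S3]{SS}, we have $V_1\cong\mathbb{D}\mathbb{D}V_1$ and therefore
\[
R\opn{Hom}_G(V_2\otimes V_3,V_1)\cong R\opn{Hom}_G(\mathbb{D}V_1\otimes V_2\otimes V_3,\F).
\]
The complex $\mathbb{D}V_1$ is bounded. Its cohomology has finite length, by Kohlhaase's computation of the higher smooth duals of the irreducible representations \cite[\S5]{Koh}. We conclude by the first assertion.
\end{proof}

\section{Finite generation over the Hecke algebra}\label{SecFG}

\subsection{Local--global compatibility}

Write $\overline{\Pi}_i=\Pi_i/\varpi$. The following is a consequence of work of Pa\v{s}k\={u}nas and Pan.

\begin{proposition}\label{FinLength}
A $\TT_i[G]$-subquotient of $\overline{\Pi}_i^{\oplus r}$ which is killed by $\m_i$ has finite length over $G$.
\end{proposition}

\begin{proof}
By \cite{Pas} (see also \cite[\S1]{PT}), the category of locally admissible representations of $G$ is a product of blocks. Each block is dual to the category of compact modules over a ring $\mathcal{E}$ which is finite over its centre. This centre is the fixed-determinant pseudodeformation ring $R$ of a residual representation of $\opn{Gal}_{\Q_p}$.

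The Galois representation over $\TT_i$, suitably normalised, singles out a block and a local homomorphism $R\to\TT_i$. Pan's theorem states that $\overline{\Pi}_i$ lies in this block, and that the action of $R$ as the centre agrees with its action through $\TT_i$. See \cite[\S3.5]{Pan1} for definite quaternion algebras and \cite[\S6.3]{Pan2} for modular curves. The proof does not depend on $\Sigma$. Indeed, as $\m_i$ is non-Eisenstein, $\Pi_i$ is a direct summand of a finite sum of copies of $C(K_0,\OO)$, so its $K_0$-algebraic vectors are dense. These come from classical forms of level prime to $p$, on which both actions are given by the trace of the associated crystalline representation.

A subquotient as in the statement is admissible, so it corresponds to a finitely generated $\mathcal{E}$-module. This module is killed by the maximal ideal of $R$, and hence has finite length.
\end{proof}

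\subsection{Proof of finite generation}

Choose a polynomial ring $P=\OO[x_1,\dots,x_r]$ whose variables are divided into three groups. The variables in the $i$-th group map to elements of $\m_i$ which topologically generate $\TT_i$. Put $\mathfrak{n}=(\varpi,x_1,\dots,x_r)$, so that $\TT$ is a quotient of the $\mathfrak{n}$-adic completion $\widehat{P}$.

We use some standard properties of derived complete modules \cite[Tag 091N]{Sta}. Derived completeness can be checked one generator of $\mathfrak{n}$ at a time. It is preserved by kernels, cokernels, extensions and products. A derived complete $P$-module $M$ with $M/\mathfrak{n}M$ finite is a finitely generated $\widehat{P}$-module.

\begin{proof}[Proof of Theorem \ref{MainThm}(1)]
Using the functorial resolution by coinduced representations, we regard
\[
\mathcal{C}_0=R\opn{Hom}_\Gamma(\overline{\Pi}_2\otimes\overline{\Pi}_3,\overline{\Pi}_1)
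\]
as a complex of $P$-modules.

We first show that its cohomology is derived complete. Let $y$ be a variable in the second or third group. Then $\overline{\Pi}_2\otimes\overline{\Pi}_3$ is the increasing union of the kernels of the powers of $y$, and we apply the Milnor exact sequence. Now let $y$ be in the first group. Resolve $\overline{\Pi}_2\otimes\overline{\Pi}_3$ by direct sums of representations $\opn{c-Ind}_U^\Gamma\F$, with $U$ compact open. This gives a first quadrant spectral sequence whose terms are products of groups $\rH^j(U,\overline{\Pi}_1)$. These groups are finite, by admissibility and the finiteness of local Galois cohomology, and $y$ is nilpotent on each. This proves derived completeness.

Let $\mathcal{C}_a$ be the cone of $x_a$ on $\mathcal{C}_{a-1}$, for $1\leq a\leq r$. All these complexes have derived complete cohomology. Up to a shift,
\[
\mathcal{C}_r=R\opn{Hom}_\Gamma(\opn{Kos}_2\otimes\opn{Kos}_3,\opn{Kos}_1),
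\]
where $\opn{Kos}_i$ is the Koszul complex of $\overline{\Pi}_i$ for the $i$-th group of variables. By Proposition \ref{FinLength}, the cohomology groups of $\opn{Kos}_i$ have finite length over $G$. If $\#\Sigma$ is even, an open subgroup of $\opn{Gal}_{\Q_p}$ therefore acts trivially on them. By Theorem \ref{LocalThm}, together with the finiteness of local Galois cohomology and Hochschild--Serre, every $\rH^j(\mathcal{C}_r)$ is finite.

There are injections
\[
\rH^j(\mathcal{C}_{a-1})/x_a\hookrightarrow\rH^j(\mathcal{C}_a).
\]
By descending induction on $a$, every $\rH^j(\mathcal{C}_a)$ is thus a finitely generated $\widehat{P}$-module.

Let $M_n$ be the $n$-th Ext group in the definition of $\bS$, so that $M_1=\rH^d(\mathcal{C}_0)$. Since the $\Pi_i$ are $\OO$-flat, we have exact sequences
\[
M_{n-1}\xrightarrow{\ \varpi\ }M_n\to M_1.
\]
They extend to long exact sequences, from which all $M_n$ are derived complete and finitely generated over $\widehat{P}$. Hence $\bS=\varprojlim M_n$ is a compact $\widehat{P}$-module. Passing to the limit shows that $\bS/\varpi$ embeds in $M_1$, and topological Nakayama shows that $\bS$ is finitely generated. As $\bS$ is $\mathfrak{n}$-adically separated, the action of $\widehat{P}$ agrees with the three functorial actions of the $\TT_i$. It therefore factors through $\TT$.
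\end{proof}

\section{The cup product and the reciprocity law}\label{SecRec}

Throughout this section $\#\Sigma$ is even, so that $J'=G$ and $J$ is compact. We fix $n$, and write $\Lambda=\Lambda_n$ and $\Pi_{i,n}=\Pi_i/\varpi^n$. All constructions will be compatible with change of $n$. We work on v-sites \cite{Sch2}; for constant coefficients on diamonds, this computes \'etale cohomology.

\subsection{The cup product}

Let $\mathcal{X}=\varprojlim_UX_U^\diamond$ over $\Q_p$, and put
\[
\mathcal{B}=[\opn{Spd}\Q_p/G]=[\opn{Spd}\Cp/\Gamma].
\]
Smooth $\Lambda[\Gamma]$-modules form a full subcategory of sheaves on $\mathcal{B}$, closed under extensions. Let $\mathcal{K}$ be the derived pushforward of $\Lambda$ along $[\mathcal{X}/G]\to\mathcal{B}$. It has a cup product and an action of $\bT$.

By the comparison theorem for proper schemes \cite[\S3.7]{Hub} and passage to the limit, the cohomology sheaves of $\mathcal{K}$ are the modules $\mathcal{H}^j=\varinjlim_U\rH^j(X_{U,\Cp},\Lambda)$. The module $\mathcal{H}^0$ consists of the functions on a finite set of components, and is Eisenstein. We have $\mathcal{H}^1=\Pi/\varpi^n$. Finally $\mathcal{H}^2=0$, because the degrees in the tower are divisible by arbitrarily large powers of $p$.

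Let $r\colon\mathcal{K}\to\mathcal{H}^1[-1]$ be the truncation map. Choose $t\in\bT$, independent of $n$, which kills $\mathcal{H}^0$ and lies in none of the $\m_i$. Since $\opn{Hom}(\mathcal{H}^0,\mathcal{K})=\opn{End}(\mathcal{H}^0)$ and $\opn{Hom}(\mathcal{H}^0[1],\mathcal{K})=0$, there is a unique morphism
\[
\tilde t\colon\mathcal{H}^1[-1]\to\mathcal{K}\qquad\text{with}\qquad\tilde t\circ r=t.
\]
By uniqueness it commutes with $\bT$. Let $s_i\colon\Pi_{i,n}[-1]\to\mathcal{K}$ be $\tilde t\circ t^{-1}$, and let $r_i\colon\mathcal{K}\to\Pi_{i,n}[-1]$ be induced by $r$. Then $r_is_i=\opn{id}$.

\begin{definition}
The morphism
\[
r_1\circ\cup\circ(s_2\otimes s_3)\colon(\Pi_{2,n}\otimes\Pi_{3,n})[-2]\to\Pi_{1,n}[-1]
\]
is an element of $\opn{Ext}^1_\Gamma(\Pi_{2,n}\otimes\Pi_{3,n},\Pi_{1,n})$. We let $\Lp\in\bS$ be the limit of these elements. We define $\Lp^g$ in the same way, using $\opn{Tr}(g_2(-)\cup g_3(-))$ as in \eqref{multg}.
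\end{definition}

\begin{remark}
The cup product is restriction to the diagonal, and the curves are defined over $\Q$. One may therefore think of $\Lp$ as the localisation at $p$ of a universal diagonal class. We will not need this interpretation.
\end{remark}

\subsection{The two period maps}

Let $E=\Q_{p^2}$, and let $\mathcal{M}$ be the Lubin--Tate space of infinite level, divided by the centre. We define it over $E$ by using a supersingular base point over $\F_{p^2}$ with Frobenius $-p$. As this Frobenius is central, the action of $J$ and the uniformisation below are defined over $E$.

Let $\PP$ and $\FL$ be the de Rham and Hodge--Tate flag varieties, both isomorphic to $\PP^1_E$. Put $\Omega=\FL\smallsetminus\PP^1(\Q_p)$. We use the following facts \cite{RZ,SW,CS}.
\begin{enumerate}
\item[(a)] The period map $\pi_{\mathrm{GM}}\colon\mathcal{M}\to\PP$ is a $J$-equivariant $G$-torsor.
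\item[(b)] The period map $\pi_{\mathrm{HT}}\colon\mathcal{M}\to\Omega$ is a $G$-equivariant $J$-torsor.
\item[(c)] There is a $G$-equivariant map $\pi_{\mathrm{HT}}\colon\mathcal{X}_E\to\FL$, invariant under tame Hecke correspondences. The preimage of $\Omega$ is $(S\times\mathcal{M})/J$, compatibly with these correspondences.
\item[(d)] There is a $G$-equivariant isomorphism $\pi_{\mathrm{HT}}^*T_\FL\cong\pi_{\mathrm{GM}}^*\OO_\PP(-2)\otimes_{\Z_p}\Z_p(-1)$ on $\mathcal{M}$.
\end{enumerate}
For (d), the Hodge--Tate filtration has sub $\opn{Lie}\otimes\Z_p(1)$ and quotient $\omega_D$, the cotangent space of the dual $p$-divisible group. The Hodge filtration identifies $\omega_D$ with $\OO_\PP(-1)$ and $\opn{Lie}$ with $\OO_\PP(1)$.

Let $N$ be the line bundle $\OO_\PP(-2)\otimes\Z_p(-1)$ on the v-site of $\PP$, and let $c\in\rH^2(\PP,\Lambda(1))$ be its Chern class, defined by the Kummer sequence. Note that this is cohomology over $E$. The use of the Chern class of a Tate twist in the next lemma is an idea which we recall from work of L.~Pan and A.~Petrov on characteristic classes of $p$-adic local systems.

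\begin{lemma}\label{Chern}
The class $c^2$ generates $\rH^4(\PP,\Lambda(2))\cong\Lambda$.
\end{lemma}

\begin{proof}
Let $h=c_1(\OO_\PP(1))$, and let $\varepsilon\in\rH^2(E,\Lambda(1))$ be the Chern class of $\Cp(1)$. Then $c=-2h-\varepsilon$. We have $h^2=0$, and $\varepsilon^2=0$ because $E$ has cohomological dimension two. Hence $c^2=4h\varepsilon$. By the projective bundle formula, it suffices to show that $\varepsilon$ generates $\rH^2(E,\Lambda(1))\cong\Lambda$.

The class $\varepsilon$ is the Kummer coboundary of the cyclotomic character $\chi$, viewed as a cocycle with values in $\Cp^\times$. Write $\chi^{p-1}=(1+p)^\eta$ with $\eta\colon\opn{Gal}_{\Q_p}\to\Z_p$. The pullback of the Kummer sequence along $\Z_p\to\Cp^\times$, $a\mapsto(1+p)^a$, is the extension given by the Kummer class of $1+p$. Thus $(p-1)\varepsilon$ is, up to sign, the cup product of $\eta$ with this Kummer class. By local class field theory, its invariant over $\Q_p$ is
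\[
\pm\eta(\opn{rec}(1+p))=\pm(p-1).
\]
Restriction to $E$ multiplies the invariant by $2$, so it remains a unit.
\end{proof}

We let $\opn{tr}\colon\rH^4(\PP,\Lambda(2))\to\Lambda$ be the isomorphism sending $c^2$ to $1$. It is $J$-invariant.

\subsection{Classes of Hodge--Tate fibres}

Let $q\colon\PP\to\mathcal{B}$ classify the torsor in (a). The sheaves $q^*\Pi_{i,n}$ are those introduced by Scholze in \cite{Sch1}. Put
\[
\mathcal{Z}=(\mathcal{X}_E\times\mathcal{M})/G=[\mathcal{X}/G]\times_{\mathcal{B}}\PP.
\]
Then $R\Gamma(\mathcal{Z},\Lambda(m))=R\Gamma(\PP,q^*\mathcal{K}(m))$, compatibly with cup products and with the actions of $\bT$ and $J$.

Cohomology on $\PP$ commutes with filtered colimits. The hypercohomology spectral sequence therefore shows that $\rH^j(\mathcal{Z},\Lambda(m))$ is the direct sum of its $\m$-power torsion submodules, as $\m$ runs over maximal ideals of $\bT$. It also shows that $s_ir_i$ is the projection to the summand for $\m_i$.

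Let $\mathcal{D}\subset\mathcal{Z}$ be the closed locus where the two Hodge--Tate period maps agree. By (a), (b) and (c),
\[
\mathcal{D}=(\mathcal{X}_E\times_\FL\mathcal{M})/G=(S\times\mathcal{M})/G=S\times\PP,
\]
with the diagonal action of $J$. Restriction to $\mathcal{D}$ gives maps
\[
\rho\colon\rH^j(\mathcal{Z},\Lambda(m))\to A/\varpi^n\otimes_\Lambda\rH^j(\PP,\Lambda(m))
\]
which respect products.

\begin{lemma}\label{Gysin}
There is a map $\alpha\colon A/\varpi^n\to\rH^2(\mathcal{Z},\Lambda(1))$ such that $\rho\alpha(a)=a\otimes c$. Both $\alpha$ and $\rho$ commute with $J$ and with the tame Hecke correspondences.
\end{lemma}

\begin{proof}
Let $\Delta\subset\FL\times\FL$ be the diagonal. The line bundle $\OO(\Delta)$ and its canonical section are $G$-equivariant. They define a line bundle on $\mathcal{Z}$ trivialised away from $\mathcal{D}$, and hence a $J$-invariant Chern class
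\[
\opn{cl}\in\rH^2(\mathcal{Z},\mathcal{Z}\smallsetminus\mathcal{D};\Lambda(1)).
\]
The restriction of this line bundle to $\mathcal{D}$ is the pullback of $N$, by (d). So $\opn{cl}$ restricts to $1\otimes c$.

By excision, a partition of $S$ into open and closed subsets decomposes the relative cohomology group as a direct sum. This makes it a module over $A/\varpi^n$. We let $\alpha(a)$ be the image of $a\cdot\opn{cl}$ in $\rH^2(\mathcal{Z},\Lambda(1))$, and then $\rho\alpha(a)=a\otimes c$.

A Hecke correspondence is a pair of finite maps from a higher tame level. They commute with $G$ and $\pi_{\mathrm{HT}}$, are \'etale near $\mathcal{D}$, and induce the usual correspondence on $S$. Hence $\rho$ commutes with pullback and trace. Both maps pull $\opn{cl}$ back to the corresponding class at higher level, so the same holds for $\alpha$ by the projection formula.
\end{proof}

\subsection{The reciprocity law}

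Let $\kappa\in\bS$, $a\in A_2/\varpi^n$ and $a'\in A_3/\varpi^n$. We have classes
\[
r_2\alpha(a)\in\rH^1(\PP,q^*\Pi_{2,n}(1)),\qquad r_3\alpha(a')\in\rH^1(\PP,q^*\Pi_{3,n}(1)).
\]
Their cup product on $\PP$ lies in $\rH^2(\PP,q^*(\Pi_{2,n}\otimes\Pi_{3,n})(2))$, which $\kappa$ maps to $\rH^3(\PP,q^*\Pi_{1,n}(2))$. We set
\begin{equation}\label{DefPhi}
\Phi(\kappa)(a,a')=\opn{tr}\circ\rho\circ s_1\circ\kappa\,\big(r_2\alpha(a)\cup r_3\alpha(a')\big)\in A_1/\varpi^n.
\end{equation}
The following contains Theorem \ref{ThmB}.

\begin{theorem}\label{Rec}
Formula \eqref{DefPhi} defines a $\bT^{\otimes3}$-linear map $\Phi\colon\bS\to\bB$, and $\Phi(\Lp^g)=\opn{mult}_g$ for all $g$.
\end{theorem}

\begin{proof}
The maps $\alpha$, $\rho$, $r_i$ and $s_i$ commute with $\bT$, which gives the linearity. The group $J$ acts on $\PP$ over $\mathcal{B}$, so it commutes with every map in \eqref{DefPhi}. Passing to the limit over $n$, we obtain $\Phi(\kappa)\in\bB$.

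The class $\alpha(a)$ is killed by a power of $\m_2$, so $s_2r_2\alpha(a)=\alpha(a)$, and likewise for $a'$. Similarly $\rho s_1r_1=\opn{pr}_{A_1}\rho$. By the definition of $\Lp$ and Lemma \ref{Gysin},
\[
\Phi(\Lp)(a,a')=\opn{pr}_{A_1}\opn{tr}\rho\big(\alpha(a)\cup\alpha(a')\big)=\opn{pr}_{A_1}\opn{tr}(aa'\otimes c^2)=\opn{pr}_{A_1}(aa').
\]
Since $\rho$ commutes with tame translations and traces, the same computation applies to $\Lp^g$.
\end{proof}

\section{\texorpdfstring{$p$}{p}-adic \texorpdfstring{$L$}{L}-functions}\label{SecL}

We return to an arbitrary $\Sigma$, and construct linear forms on $\bB$.

\subsection{Symmetry and the balanced region}\label{SecBal}

Let $U\subset J$ be compact open, and let $b\colon A\hatot A\to A$ be $U$-equivariant. Define a measure on the quotient $S^3/U$ by the diagonal action:
\[
\mu_{b,U}(F)=\sum_{s\in S/U}b\big(F(s,\cdot,\cdot)\big)(s).
\]
Since $U$ acts freely on $S$, the map $b\mapsto\mu_{b,U}$ is a bijection onto the $\OO$-valued measures. For $U'\subset U$ we have $\mu_{b,U'}=\mu_{b,U}\circ\opn{Tr}_{U/U'}$. Moreover, $b$ is $J$-equivariant if and only if this system of measures is invariant under translation by $J$.

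These conditions are symmetric in the three factors. The correspondences $T_\ell$ are self-transpose, so the three Hecke actions on $b$ become the Hecke actions in the three variables of $F$. The product of functions corresponds to the counting measure on the diagonal. Consequently, any permutation of the indices gives a Hecke-linear identification of the corresponding modules $\bB$. It preserves $\opn{mult}_{(1,1)}$, as well as the set of all $\opn{mult}_g$. In treating unbalanced data, we may therefore assume that $f_1$ is dominant.

For a balanced datum $\ff$ of level $U$ and $b\in\bB$, put
\[
\lambda'_\ff(b)=\mu_{b,U}(F_\ff),\qquad F_\ff(s_1,s_2,s_3)=\langle f_1(s_1),f_2(s_2),f_3(s_3)\rangle.
\]

\subsection{Brackets on the basic locus}

Let $U\subset J'$ be compact open. Let $\mathcal{M}_U$ be the Rapoport--Zink curve over $\Cp$ of level $U$, divided by the centre. It belongs to the Drinfeld tower if $\#\Sigma$ is odd, and to the Lubin--Tate tower if $\#\Sigma$ is even. The group $J$ acts continuously on it, and the period map $\mathcal{M}_U\to\PP^1$ is \'etale and equivariant.

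By $p$-adic uniformisation \cite[Ch.~6]{RZ}, the quotient $X_U^{\mathrm{b}}=(S\times\mathcal{M}_U)/J$ is the whole curve $X_{U,\Cp}^{\mathrm{an}}$ in the odd case, and its supersingular locus in the even case. Let $\mathcal{V}_k$ be the Fr\'echet space $\rH^0(\mathcal{M}_U,(\Omega^1)^{\otimes k/2})$. We obtain a Hecke-equivariant identification
\begin{equation}\label{Unif}
\mathcal{N}_k^U:=\rH^0(X_U^{\mathrm{b}},\omega^k)=C(S,\mathcal{V}_k)^J=(A\hatot\mathcal{V}_k)^J.
\end{equation}

On $\PP^1$, with coordinate $z$, the Rankin--Cohen bracket is the $\opn{PGL}_2$-invariant operator
\begin{equation}\label{RC}
[\varphi\,dz^{k/2},\psi\,dz^{l/2}]_\nu=\sum_{j=0}^\nu(-1)^j\binom{\nu+k-1}{\nu-j}\binom{\nu+l-1}{j}\varphi^{(j)}\psi^{(\nu-j)}\,dz^{(k+l)/2+\nu}.
\end{equation}
It makes sense on any curve with a projective structure. The complex and $p$-adic period maps both induce the projective structure defined by the Gauss--Manin connection and the Hodge filtration. Hence the classical bracket on $X_U$ pulls back to the continuous $J$-equivariant map $\mathcal{V}_k\hatot\mathcal{V}_l\to\mathcal{V}_{k+l+2\nu}$ given by \eqref{RC}.

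Let $\ff$ be an unbalanced datum. Then $f_i\in(A_i\hatot\mathcal{V}_{k_i})^J$, and for $b\in\bB$ we may define
\[
[f_2,f_3]_{b,\nu}=\big(b\hatot[\,\cdot\,,\cdot\,]_\nu\big)(f_2\otimes f_3)\in(A_1\hatot\mathcal{V}_{k_1})^J\subset\mathcal{N}^U_{k_1}.
\]
For $b=\opn{mult}_g$, this is the $\m_1$-component of the classical form $\opn{Tr}[g_2f_2,g_3f_3]_\nu$.

\subsection{A linear functional}

If $\#\Sigma$ is odd, then $\mathcal{N}^U_{k_1}$ is the space of classical forms by GAGA, and we put $\tilde\ell_{f_1}=\ell_{f_1}$.

Suppose that $\#\Sigma$ is even. Put $k=k_1$ and $\mathcal{N}_k=\varinjlim_U\mathcal{N}_k^U$. Let $\p\subset\bT\otimes\Cp$ be the maximal ideal of $f_1$, and let $V\subset\mathcal{N}_k$ be the space of classical forms killed by $\p$.

\begin{proposition}\label{Extend}
If $f_1$ is not $\theta$-critical, then $V\cap\p\mathcal{N}_k=0$.
\end{proposition}

\begin{proof}
Suppose that the intersection is non-zero. By strong multiplicity one, $V$ is irreducible under $G$ and the full Hecke algebra of level $K^p$, so $V\subset\p\mathcal{N}_k$. As $\bT$ acts semisimply on classical forms, every classical form of weight $k$ then lies in $\p\mathcal{N}_k$.

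\emph{Step 1: primitives.} The curve $\mathcal{M}_U$ is a finite union of wide open curves. The kernel and cokernel of $\Theta\colon\mathcal{V}_{2-k}\to\mathcal{V}_k$ are therefore the finite-dimensional spaces $W_k\otimes\rH^j_{\mathrm{dR}}(\mathcal{M}_U)$, for $j=0,1$. The Lie algebra of $J$ acts on $\mathcal{M}_U$ by vector fields, so $J$ acts smoothly on de Rham cohomology. The functor $C(S,-)^J$ is exact, since $J$ acts freely on $S$. Hence the kernel and cokernel of $\Theta\colon\mathcal{N}_{2-k}\to\mathcal{N}_k$ are spaces of classical automorphic forms on $B$, and $\bT$ acts semisimply on them. The kernel $Z$ is finite-dimensional, because $\pi_0(\mathcal{M}_U)$ is a quotient of $\Q_p^\times/\Q_p^{\times2}$ \cite{Str}.

The image of $V$ in the cokernel is killed by $\p$ and lies in $\p$ times the cokernel, so it is zero. Let $V'$ be the generalised $\p$-eigenspace in $\Theta^{-1}(V)$. We have an exact sequence
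\[
0\to Z[\p]\to V'\to V\to0.
\]
An element of $\p$ induces a $G$-equivariant map $V\to Z$. This map vanishes, as $V$ is a finite sum of infinite-dimensional irreducible representations of $G$. Thus
\[
V'=\{F\in\mathcal{N}_{2-k}[\p]:\Theta F\in V\},
\]
and this is a non-zero smooth representation of $G$ of finite length.

\emph{Step 2: cutting off at the ends.} Let $\mathscr{R}$ be the space of germs of sections of $\omega^{2-k}$ at the ends of the supersingular locus. Let $\mathscr{M}^\dagger\subset\mathscr{R}$ be the space of overconvergent sections on the ordinary locus. We take both in the limit over $U$. They are $G$-equivariant modules over $C^\infty(\PP^1(\Q_p),\Cp)$, and this module structure commutes with $\bT$. Mayer--Vietoris gives an exact sequence
\[
0\to\varinjlim_U\rH^0(X_U,\omega^{2-k})\to\mathcal{N}_{2-k}\to\mathscr{R}/\mathscr{M}^\dagger\to\varinjlim_U\rH^1(X_U,\omega^{2-k}).
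\]
The first term is zero or Eisenstein, so it is killed by some $T\equiv1\pmod\p$. In particular $V'$ embeds in $\mathscr{R}/\mathscr{M}^\dagger$. We claim that its image is stable under $C^\infty(\PP^1(\Q_p),\Cp)$.

Take $F\in V'$ and a locally constant function $e$, both of level $U$. For $h\in\mathcal{N}_k^U$, let $\opn{Res}(eFh)$ be the sum of the residues of $eFh$ at all the ends. The Hecke operators are self-adjoint for this pairing, so it vanishes for $h\in\p\mathcal{N}_k^U$. It therefore vanishes for all classical cusp forms $h$. By Serre duality, expressed through residues \cite{Cole}, the class of $eF$ in $\rH^1(X_U,\omega^{2-k})$ is zero.

Hence $eF\equiv F_e\pmod{\mathscr{M}^\dagger}$ for some $F_e\in\mathcal{N}_{2-k}$. Replacing $F_e$ by $TF_e$, we may assume that $\p F_e=0$. At the ends, $\Theta F_e$ differs from $e\Theta F$ by an overconvergent section, and $e\Theta F$ is itself overconvergent. So $\Theta F_e$ extends to the whole curve, and $F_e\in V'$. This proves the claim.

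\emph{Step 3: conclusion.} By Step 2, $V'$ is the space of sections of a $G$-equivariant sheaf on $\PP^1(\Q_p)$. Thus $V'\cong\opn{Ind}_Q^G\tau$, where $\tau\neq0$ is its stalk at $\infty$ \cite[\S2]{BZ}. The open cell contributes a copy of $\tau$ to the Jacquet module of $V'$, so $\tau$ is finite-dimensional.

Let $w$ be the Weyl element, and let $v\in\tau$ be an eigenvector of $w\delta w^{-1}$. Let $F\in V'$ be the function supported on $QwN_0$ with value $v$ on $wN_0$. It is $N_0$-invariant, and it is an eigenvector of $U_p$ with non-zero eigenvalue. Its translates span an infinite-dimensional space, so $F\notin Z$ and $f=\Theta F$ is a non-zero element of $V$.

The germ of $F$ at $\infty$ vanishes. This means that, at a small enough level, $F$ agrees with an overconvergent section $F^\dagger$ at the ends adjoining the affinoid above $\infty$. By analytic continuation, $f=\Theta F^\dagger$ on a strict neighbourhood of this affinoid. So $f_1$ is $\theta$-critical.
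\end{proof}

The functional $\ell_{f_1}$ factors through the projection of the classical forms to $V^U$. If $f_1$ is not $\theta$-critical, Proposition \ref{Extend} allows us to extend it to a linear form
\[
\tilde\ell_{f_1}\colon\mathcal{N}_k^U/\p\mathcal{N}_k^U\to\Cp.
\]
We fix such an extension. This choice involves only $f_1$.

\subsection{Interpolation property}

For a good unbalanced datum $\ff$ and $b\in\bB$, put
\[
\lambda'_\ff(b)=\tilde\ell_{f_1}\big([f_2,f_3]_{b,\nu}\big).
\]

\begin{definition}\label{DefLambda}
For any good test datum $\ff$, we set $\lambda_\ff=\lambda'_\ff\circ\Phi\colon\bS\to\Cp$.
\end{definition}

\begin{proof}[Proof of Theorem \ref{MainThm}(2)--(4)]
By construction, $\bT^{\otimes3}$ acts on $\lambda'_\ff$ through $x$. The same holds for $\lambda_\ff$ by Theorem \ref{Rec}. After enlarging $\OO$ so that it contains the values of $x$, the kernel of $x$ is generated by the elements $x_a-x(x_a)$, where $x_1,\dots,x_r$ are the variables of \S\ref{SecFG}. Hence $\lambda_\ff$ factors through $\bS\otimes_{\TT,x}\Cp$.

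For either parity of $\#\Sigma$ we have $\Phi(\Lp^g)=\opn{mult}_g$. It follows that $\lambda_\ff(\Lp^g)$ is, up to a non-zero index, the period of $(f_1,g_2f_2,g_3f_3)$. For $g=(1,1)$ it is exactly $I(\ff)$. This proves (2).

For (3), fix $U\subset J$. The space $S^3/U$ is a finite union of copies of $U\times U$. As the eigenforms and the balanced weights vary, the functions $F_\ff$ span the diagonally invariant $U^3$-algebraic functions on $S^3$. These are the functions which are polynomial on each copy of $U\times U$, and they are dense. Projecting to the component of $(\m_1,\m_2,\m_3)$, we see that an element $b\in\bB$ killed by all balanced $\lambda'_\ff$ has $\mu_{b,U}=0$. Hence $b=0$.

For (4), part (1) shows that the submodule of $\bS$ generated by all the $\Lp^g$ is generated by those with $g$ in a finite set $\mathcal{G}$. By (2), $\lambda_\ff$ is non-zero on some $\Lp^g$ if and only if it is non-zero on one with $g\in\mathcal{G}$. The tame translates of the forms of level $K^p$ span the finite parts of the three automorphic representations, and the period is invariant under simultaneous translation. So $\lambda_\ff(\Lp^g)$ is non-zero for some $\ff$ and $g$ exactly when the period is not identically zero. Since $\Sigma(x)=\Sigma$, this is equivalent to $L(x,\frac12)\neq0$.
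\end{proof}

\end{document}
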